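\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}\def\H{{\mathbb H}}
\def\t{{\mathfrak t}}\def\cH{{\cal H}}\def\cF{{\cal F}}
\def\sym{{\rm Sym}}\def\sign{{\rm sign}}
\def\pf{\noindent{\bf Proof :}\ }
\def\qed{\hfill$\blacksquare$\\}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\centerline{\Large\bf Elliptic genus and positive curvature}
\vskip 7mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove that a closed spin manifold of positive sectional curvature with an effective isometric action of a $9$-dimensional torus is rationally cobordant to a multiple of a quaternionic projective space. Hence its elliptic genus is constant, and its Witten genus vanishes if it is string. The rank of the torus does not depend on the dimension.\\

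{\bf 0 Introduction}
\vskip 3mm

Let $X$ be a closed connected spin manifold of dimension $4n$, with Dirac operator $D$ and complexified tangent bundle $T_\C X$. Its elliptic genus has the expansion
\begin{align*}
\Phi(X)&=q^{-n/2}\,{\rm Ind}\Big(D\otimes\bigotimes_{m\ {\rm odd}}\Lambda_{-q^m}T_\C X\otimes\bigotimes_{m\ {\rm even}}\sym_{q^m}T_\C X\Big)\\
&=q^{-n/2}\big(\hat A(X)-\hat A(X,T_\C X)\,q+\cdots\big),
\end{align*}
where $m>0$. This is a modular function of level two, and when it is constant it equals the signature \cite{HBJ}. Positive scalar curvature kills the first coefficient. Dessai asked whether positive sectional curvature forces $\Phi(X)$ to be constant (see \cite{D2}, \cite{We}). A related conjecture of Stolz \cite{St} predicts that the Witten genus of a string manifold vanishes under positive Ricci curvature.

Dessai's question has been studied in the presence of an isometric torus action. Dessai \cite{D1}, \cite{D2} proved the vanishing of leading coefficients of $\Phi(X)$, and Weisskopf \cite{We} treated tori whose rank is logarithmic in the dimension (see also \cite{AK}). In these results a torus of fixed rank controls a bounded number of coefficients, whereas the polar part has about $n/2$ terms. The Witten genus is known to vanish when the rank exceeds $b_2(X)$ \cite{Wi}, but no bound on $b_2$ independent of the dimension is known in positive curvature.

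Results for tori of fixed rank began with Kennard, Wiemeler and Wilking. They determined the rational cohomology of the fixed components of a $T^5$-action \cite{KWW1}, and this led to proofs of Hopf's conjecture on the Euler characteristic with $T^5$, $T^4$ and $T^3$-symmetry \cite{KWW1}, \cite{N}, \cite{NW}. They also found the rational cohomology of $X$ itself, for a $T^7$-action if the odd Betti numbers vanish \cite{KWW1}, and for a $T^9$-action under a connectedness assumption on the isotropy groups \cite{KWW2}. Rational cohomology, however, does not determine Pontrjagin numbers.

In this paper we answer Dessai's question for all $X$ with $T^9$-symmetry, with no assumption on the dimension, the Betti numbers or the isotropy groups. In fact we determine all Pontrjagin numbers of $X$ up to a common factor. For string manifolds they are all zero, which gives Stolz's conjecture in this class. The question without symmetry is not settled here.

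The method comes from the vanishing theorem of Dong, Liu and Ma \cite{DLM}, which builds on \cite{Liu}. There the Dirac operator on loop space is twisted by a bundle of modules for a vertex operator algebra. Modular invariance carries regularity from real points to all points, and a negative anomaly then forces the index to vanish. That argument is local along each possible pole. We use this to apply it to a single class of fixed components, which need not be the fixed set of any manifold, and to a twisting bundle which exists only in the cohomology of certain isotropy submanifolds. The vertex operator algebra is the affine one for $sl_2$ at level $n-1$. Its $n$ irreducible modules give $n$ equations, which is just enough to determine the Pontrjagin classes.

To compute the anomaly we need the isotropy weights exactly, and not only up to rational factors. We obtain them by applying the fixed point theorem of \cite{KWW1} to disconnected subgroups. The study of the one-skeleton through its faces of small rank is taken from \cite{GW} and \cite{KWW1}. The idea of recovering Pontrjagin classes from vanishing twisted indices goes back to work on Petrie's conjecture \cite{Ha}, \cite{D3}.

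In Section 1 we divide the fixed components into classes and show that every class that can contribute to a Pontrjagin number has the weights of a linear action on $\H P^n$. In Section 2 we state the main theorem, prove the vanishing theorem for such a class, and deduce the result.

\section{\normalsize Torus actions on positively curved spin manifolds}

Throughout, $X$ is a closed connected spin manifold of dimension $4n$ with positive sectional curvature, and $T=T^9$ acts effectively by isometries. Cohomology has rational coefficients. Let $\t$ be the Lie algebra of $T$, $L$ its character lattice, $R=H^*(BT)=\sym(L_\Q)$, and $K$ the fraction field of $R$.

\subsection{\normalsize Isotropy submanifolds}

A component $F$ of the fixed point set is called a {\em vertex}, and $\mu_F$ denotes its total Betti number. The {\em weights at $F$} are the weights of its normal bundle, taken up to sign and with multiplicity. They generate $L$.

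For a subgroup $\Lambda\subset L$, let $Y(\Lambda,F)$ be the component through $F$ of the fixed set of $\bigcap_{\lambda\in\Lambda}\ker\lambda$. It is totally geodesic and of even dimension, and its weights at $F$ are those which lie in $\Lambda$. For a subspace $U\subset L_\Q$ we call $Y(U,F)=Y(U\cap L,F)$ a {\em flat of rank} $\dim U$. The flat $Y(\Q\lambda,F)$ is the {\em line} through $F$ with {\em direction} $\lambda$. Lines of an invariant submanifold are defined in the same way.

We use the following result \cite[Theorem A]{KWW1}.

\begin{thm}\label{kww}
If $T^5$ acts effectively and isometrically on a closed connected orientable manifold of positive sectional curvature, then each component of the fixed set has the rational cohomology of a sphere, a complex projective space or a quaternionic projective space.
\end{thm}

Call a closed oriented manifold $Y$ a {\em model of type} $d$ if $H^*(Y)=\Q[v]/(v^{m+1})$ with $\deg v=2d$ and $m\geq1$, where $d\leq2$ if $m\geq2$. We recall the standard facts about torus actions on models (see \cite[Chapter VII]{Br}, \cite[Chapter IV]{Hs}, \cite{CS}).

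\begin{lem}\label{std}
Let $T$ act on a model $Y$ of type $d$. Lift $v$ to a generator of the $R$-algebra $H_T^*(Y)$, and let $\eta_F\in R$ be its value at a point of the vertex $F$.

{\rm(a)} The $\eta_F$ are distinct, and $\bigoplus_FH^*(F)\otimes K=K[v]/\prod_F(v-\eta_F)^{\mu_F}$.

{\rm(b)} Each fixed component of a subtorus is a point or a model of type at most $d$. Two vertices lie in the same component exactly when their $\eta$'s agree on the Lie algebra of the subtorus.

{\rm(c)} Let $\ell_F\in R$ be the coefficient of the generator of $H^*(F)$ in $v|_F$, with $\ell_F=1$ if $F$ is a point. The product of the weights at $F$ is a nonzero rational multiple of
$\ell_F^{\mu_F-1}\prod_{G\neq F}(\eta_F-\eta_G)^{\mu_G}$.

{\rm(d)} A class on $Y^T$ extends to $H_T^*(Y)$ if it extends to every line of $Y$.
\end{lem}

Part (c) follows by localizing the integral of $(v-\eta_F)^{\mu_F-1}\prod_{G\ne F}(v-\eta_G)^{\mu_G}$. By (b) and (c), any two vertices $F,G$ of $Y$ lie on a line of $Y$, and the possible directions are the linear factors of $\eta_F-\eta_G$.

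\begin{prop}\label{iso}
If $\Lambda$ has rank at most $4$, then $Y=Y(\Lambda,F)$ is a point or a model. In particular it is orientable.
\end{prop}

\pf Choose weights $w_1,\dots,w_s$ at $F$ which form a basis of $L_\Q/\Lambda_\Q$, so that $s\geq5$. Put $N=Y(\Lambda+\sum\Z w_i,F)$. The subtorus annihilated by $\Lambda$ acts on $N$ with finite kernel. Since $(\Lambda+\sum\Z w_i)\cap\Lambda_\Q=\Lambda$, the manifold $Y$ is one of its fixed components. The same is true for a generic $5$-dimensional subtorus of it. The normal bundle of $Y$ in $N$ is orientable. Applying Theorem \ref{kww} to the orientation cover of $N$, we find that the components of the orientation cover $\tilde Y$ of $Y$ are points or models. It remains to show that $Y$ is orientable.

If $\Lambda$ has rank at most one, then $Y$ is a fixed component of a single element of finite order in $T$. Such an element lies in a circle, so $Y$ is orientable because $X$ is spin \cite[Section 10]{BT}.

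In general, suppose that $\tilde Y$ is connected. Since $F$ is orientable, it has two lifts, and they lie on a line of $\tilde Y$. The image of this line is $Z=Y(\Lambda\cap\Q\lambda,F)$ for some $\lambda$. Now $Z$ is orientable by the previous case, and so is its normal bundle in $Y$. Hence the cover is trivial over $Z$, and the two lifts of $F$ cannot be connected above $Z$. This is a contradiction. \qed

Say that two vertices are equivalent if they lie on a common line. Two lines through a vertex lie in a flat of rank at most two, so this is an equivalence relation. For a class $\Gamma$ put $\mu(\Gamma)=\sum_{F\in\Gamma}\mu_F$. Let $\cH_\Gamma\subset\bigoplus_{F\in\Gamma}H_T^*(F)$ be the ring of elements which extend to every line through a vertex of $\Gamma$. It contains the equivariant Pontrjagin classes of $X$. With $N_F$ the normal bundle of $F$, oriented compatibly with $F$ and $X$, set
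\[
I_\Gamma(h)=\sum_{F\in\Gamma}\int_F\frac{h}{e(N_F)} .
\]
For $h\in\cH_\Gamma$ this is a polynomial. Indeed, group the vertices by lines $Y$ with a given direction $\lambda$. Each group contributes $\int_Yh/e(N_Y)$, whose denominator is prime to $\lambda$. Thus $I_\Gamma:\cH_\Gamma\to R$ lowers degrees by $4n$. For a monomial $p_\omega$ of degree $4n$ in the Pontrjagin classes, localization gives
\begin{equation}\label{sum}
p_\omega[X]=\sum_\Gamma I_\Gamma(p_\omega).
\end{equation}

We shall often use that a finite multiset of nonzero elements of a rank one lattice, taken up to sign, is determined by the number of its members in each subgroup.

\begin{lem}\label{small}
If $\mu(\Gamma)\leq2$, then $I_\Gamma(p_\omega)=0$.
\end{lem}

\pf Since $I_\Gamma(1)=0$, it suffices to show that the Pontrjagin classes restrict to elements of $R$ which do not depend on the vertex. Let $\Lambda$ have rank one. If $Y(\Lambda,F)\neq F$, it has total Betti number at least two, so it contains all of $\Gamma$. In particular $\Gamma$ is not a single point.

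If $\Gamma$ consists of two points, it follows that they have equally many weights in each $\Lambda$. So they have the same weights.

Otherwise $\Gamma$ is a single rational sphere $F$, and $p(F)=1$ by the signature theorem. Let $N_\Lambda$ be the normal bundle of $F$ in $Y(\Lambda,F)$. Localizing the integral of $1$ gives $\int_Fe(N_\Lambda)^{-1}=0$, so $e(N_\Lambda)\in R$. By descending induction on divisibility, the Euler class of each weight bundle lies in $R$. Hence its rational Chern classes vanish. \qed

\subsection{\normalsize The weights of a class}

We now fix a class $\Gamma$ with $\mu(\Gamma)\geq3$. All vertices and flats below belong to $\Gamma$.

\begin{lem}\label{gen}
There are $d\in\{1,2\}$ and $v\in\cH_\Gamma$ of degree $2d$, with values $\eta_F$, for which Lemma \ref{std} {\rm(a)} and {\rm(c)} hold with $F,G$ running over $\Gamma$. Two vertices $F,G$ lie on a line with direction $\lambda$ exactly when $\lambda$ divides $\eta_F-\eta_G$. The class $v$ extends to every flat of rank at most $4$, and $4n=2d(\mu(\Gamma)-1)$.
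\end{lem}

\pf First, no flat of rank at most $4$ has type $\geq3$. Such a flat is a rational sphere. Using at most three of its weights, we find inside it a flat of rank at most $3$ which still has type $\geq3$. Adding the direction of a line to another vertex of $\Gamma$, we obtain a flat of rank at most $4$ with total Betti number at least three. Its type is at most $2$, which contradicts Lemma \ref{std}(b).

Next, a flat $Y$ of type $2$ contains one of type $2$ and rank at most $2$. If $Y$ has only one vertex, this is clear from Lemma \ref{std}(c). Otherwise take vertices $F\neq G$ and let $U$ be spanned by the two factors of $\eta_F-\eta_G$. By (b) and (c), the flat $Y(U,F)$ has more than $\sum\mu_{G'}$ weights at $F$, where $G'$ runs over its other vertices. So it is not of type $1$.

Let $d$ be the largest type of a flat of rank at most $4$. Choose a flat $Y_0$ of type $d$ and rank at most $2$, with generator $v_0$. Every flat $Y\supset Y_0$ of rank at most $4$ has type $d$. The restriction $H_T^{2d}(Y)\to H_T^{2d}(Y_0)$ is bijective: each side is spanned by $R^{2d}$ and a generator, and by (a) the generator of $Y$ does not restrict to an element of $R$. So $v_0$ extends uniquely to a generator on $Y$.

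Each vertex is joined to $Y_0$ by a line. Hence $Y_0$ and any two vertices, or $Y_0$ and any line, lie in a flat of rank at most $4$. By uniqueness the extensions of $v_0$ define an element $v\in\cH_\Gamma$. Statements (a), (c) and the description of lines can be checked in these flats, since each of them involves two vertices or one direction at a time. The extension to other flats follows from (d), and the last formula by comparing degrees in (c). \qed

The next normal form is analogous to that of Hsiang and Su \cite{HS}.

\begin{lem}\label{squares}
Let $d=2$. After multiplying $v$ by a nonzero rational number and adding an element of $R$, we have $\eta_F=a_F^2$ with $a_F\in L_\Q$.
\end{lem}

\pf Normalize $\eta_F=0$ for one vertex $F$. All differences $\eta_G-\eta_H$ are products of two rational linear forms. For $G\neq F$ let $P_G$ be the span of the factors of $\eta_G$. By (c) the $P_G$ together span a space of dimension at least $8$. If $P_G\cap P_H=0$, then $\eta_G-\eta_H$ has rank $\dim P_G+\dim P_H$, so both spaces have dimension one.

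Suppose that some $P_G$ has dimension two. Then the two-dimensional $P_G$ meet pairwise and contain all the one-dimensional ones. Since they do not lie in a $3$-space, they contain a common vector $e$, which spans every one-dimensional $P_G$. A form $\eta_G$ of rank two can be written as $eb_G$ or as $\gamma_Gb_G^2+\alpha_Ge^2$ with $\gamma_G\neq0$. If $P_G\neq P_H$, then $\eta_G-\eta_H$ has rank three unless both are of the first kind, or both are of the second kind with $\alpha_G=\alpha_H$. So all are of the same kind.

In the first case all vertices lie on one line with direction $e$. On it $v$ is a polynomial in a generator whose values are multiples of $e$, or of $e^2$. Then all $\eta_G$ lie in $\Q e^2+\Q e\ell$ for a single linear form $\ell$, which is impossible. In the second case we subtract the common term $\alpha e^2$.

We may therefore assume that $\eta_G=c_Gb_G^2$ for all $G$. If $b_G,b_H$ are independent, then $c_Gc_H$ is a square because $\eta_G-\eta_H$ factors over $\Q$. So the $c_G$ agree up to squares. \qed

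We describe both cases by a finite set $A\subset L_\Q$ and a map $a\mapsto F_a$. If $d=1$, then $A=\{\eta_F\}$, and {\em independent} will mean affinely independent. If $d=2$, then $A=\{\pm a_F\}$ with $F_{-a}=F_a$, and {\em independent} will mean linearly independent. In both cases $A$ spans a space of dimension at least $8$.

\begin{lem}\label{plane}
Let $a,b,c\in A$ be independent, $U=\Q(b-a)+\Q(c-a)$ and $\Pi=a+U$. The flat $P=Y(U,F_a)$ has type $1$, and $e\mapsto F_e$ is a bijection from $A\cap\Pi$ to its vertices. It has a generator $x$ with value $e$ at $F_e$ and with $x^d=v$. For $\Lambda\subset U\cap L$ and $e\in A\cap\Pi$, the manifold $Y(\Lambda,F_e)$ is $F_e$ or has type $1$ with generator $x$.
\end{lem}

\pf The vertices are given by the description of lines in Lemma \ref{gen}. If $d=1$, then $v$ is not constant on $P$ and we take $x=v$.

Let $d=2$. If $P$ had type $2$, it would have a generator with values in $\sym^2U$, and so $b^2-a^2\in\sym^2U$. This is false because $a+b\notin U$. So $P$ has type $1$. The differences of the values of a generator $x$ at $F_a,F_b,F_c$ are proportional to $b-a$, $c-a$, $c-b$. We can thus arrange that these values are $a,b,c$. Write $v=\kappa x^2+\ell x+\delta$ with $\kappa\in\Q$ and $\ell,\delta\in R$. Comparing values gives
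\begin{equation}\label{three}
(\kappa-1)(a+b)+\ell=0=(\kappa-1)(a+c)+\ell .
\end{equation}
Hence $\kappa=1$, $\ell=0$ and $\delta=0$. The value of $x$ at $F_e$ is then $\pm e$, and it lies in $\Pi$, so it is $e$.

If $Y(\Lambda,F_e)\neq F_e$, it is a model by Proposition \ref{iso}. By Lemma \ref{std}(a) for $P$, the restriction of $x$ to it is not in $R$. This gives the last statement. \qed

\begin{lem}\label{exact}
After rescaling $A$, the following holds for every independent pair $a,b\in A$. For $\Lambda\subset\Q(a-b)\cap L$, we have $F_b\subset Y(\Lambda,F_a)$ exactly when $a-b\in\Lambda$. The weights at $F_a$ with direction $a-b$ are the $a-e$, with multiplicity $\mu_{F_e}$, where $e\neq a$ runs over the points of $A$ on the affine line through $a$ and $b$.
\end{lem}

\pf Let $S(a,b)$ be the set of subgroups $\Lambda\subset\Q(a-b)\cap L$ with $F_b\subset Y(\Lambda,F_a)$. It is nonempty, and it is finite because each member contains a weight. Call the pair {\em good} if $S(a,b)$ is closed under intersection. In that case let $\Z w_{ab}$ be its smallest member. In the situation of Lemma \ref{plane}, two vertices of $Y(\Lambda,F_a)$ lie on a line of that manifold. So for $\Lambda\subset U\cap L$,
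\begin{equation}\label{join}
F_b\subset Y(\Lambda,F_a)\iff\Lambda\cap\Q(a-b)\in S(a,b).
\end{equation}

There is a good pair. By the Sylvester--Gallai theorem, a plane $\Pi$ as in Lemma \ref{plane} contains an affine line with exactly two points $a,b$ of $A$. Counting dimensions in type $1$, we see that a subgroup belongs to $S(a,b)$ exactly when it contains all weights at $F_a$ with direction $a-b$.

Now let $a,b,c$ be independent and let $(b,c)$ be good. Take $\Lambda_1,\Lambda_2\in S(a,b)$ and $\Lambda_3\in S(a,c)$. Then $Y(\Lambda_i+\Lambda_3,F_a)$ contains $F_b$ and $F_c$ for $i=1,2$. By (\ref{join}),
\[
w_{bc}\in(\Lambda_1+\Lambda_3)\cap(\Lambda_2+\Lambda_3)=(\Lambda_1\cap\Lambda_2)+\Lambda_3 .
\]
The isotropy submanifold of this last subgroup through $F_a$ therefore contains $F_c$, and with it $F_b$. By (\ref{join}) again, $\Lambda_1\cap\Lambda_2\in S(a,b)$. So $(a,b)$ is good.

Any two independent pairs $(a,b)$ and $(a',b')$ are linked by such steps. Choose $e,f\in A$ independent of these four points and of each other, and pass through $(a,e)$, $(e,f)$, $(a',e)$. Hence all independent pairs are good.

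Write $w_{ab}=\pm\rho_{ab}(a-b)$ with $\rho_{ab}>0$. For an independent triple, (\ref{join}) gives $w_{bc}\in\Z w_{ab}+\Z w_{ac}$, so $\rho_{bc}\in\Z\rho_{ab}$. By symmetry $\rho_{bc}=\rho_{ab}$. Thus $\rho_{ab}$ is constant, and we rescale it to $1$. Finally, by Lemma \ref{plane} the number of weights at $F_a$ in a subgroup $\Lambda\subset\Q(a-b)\cap L$ is the sum of the $\mu_{F_e}$ with $0\neq a-e\in\Lambda$. This determines the weights. \qed

\begin{lem}
We have $d=2$, and so $\mu(\Gamma)=n+1$.
\end{lem}

\pf Suppose $d=1$, so that $\mu(\Gamma)=2n+1$. The weights of the spinors at a vertex are $\frac12\sum\pm w$. Since $X$ is connected and spin, the sum of the weights modulo $2L$ does not depend on the vertex. By Lemma \ref{exact} this sum at $F_a$ is $(2n+1)a-\sum_b\mu_{F_b}b$. Hence $a-b\in2L$ for all $a,b\in A$. This is impossible, because the weights generate $L$. \qed

From now on we write $y=v$. For $a\neq0$, Lemma \ref{plane} gives
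\begin{equation}\label{root}
y|_{F_a}=(a+x_a)^2,\qquad x_a\in H^2(F_a),\qquad x_{-a}=-x_a .
\end{equation}
Also $2a=(a-c)+(a+c)\in L$, for any $c\in A$ independent of $a$.

Suppose $0\in A$. For $b\in A\setminus\{0\}$, the values of $y$ on the line through $F_0$ with direction $b$ lie in $\Q b^2$. Expanding $y$ in a generator of this line shows that $y$ is a polynomial in $b$ and that generator, with rational coefficients. So the component of $y|_{F_0}$ in $L_\Q\otimes H^2(F_0)$ lies in $b\otimes H^2(F_0)$. Using two independent $b$, we get $y|_{F_0}\in H^4(F_0)$. By (c), every weight at $F_0$ is then proportional to a point of $A$. We let $x_0$ be a formal square root of $y|_{F_0}$; only even functions of it will occur.

Put $m_b=\mu_{F_b}$ for $b\neq0$ and $m_0=2\mu_{F_0}$, so that $\sum_{b\in A}m_b=2n+2$.

\begin{prop}\label{weights}
Let $a\in A\setminus\{0\}$, let $\Lambda\subset L$ have rank one, and put $Y=Y(\Lambda,F_a)$.

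{\rm(i)} The vertices of $Y$ are the $F_b$ with $b\in A\cap(a+\Lambda)$.

{\rm(ii)} The weights at $F_a$ are the $a-b$ for $b\in A\setminus\{a\}$, with multiplicity $m_b$, except that one copy of $2a$ is omitted.

{\rm(iii)} If $2a\notin\Lambda$, there is $x\in H_T^2(Y)$ with $x|_{F_b}=b+x_b$ for all $b\in A\cap(a+\Lambda)$.
\end{prop}

\pf For directions other than that of $a$, all three statements follow from Lemmas \ref{gen}, \ref{plane} and \ref{exact}. So let $\Lambda\subset\Q a$. Choose $c\in A$ independent of $a$, and put
\[
\Lambda'=\Lambda+\Z(a-c),\qquad Y'=Y(\Lambda',F_a).
\]
This model contains $F_c$. It carries the nonconstant class $y$, so its type is at most $2$. Since $\Lambda'\cap\Q a=\Lambda$, a vertex $F_b$ with $b\in\Q a$ lies in $Y$ exactly when it lies in $Y'$.

If $b\neq0$, this happens exactly when $F_b$ and $F_c$ lie on a line of $Y'$. By Lemma \ref{exact} the condition is $c\mp b\in\Lambda'$ for one choice of sign, that is, $a\mp b\in\Lambda$.

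For $b=0$, use the Sylvester--Gallai theorem to choose independent $e,f\in A$ such that every point of $A$ in their span is proportional to $e$ or to $f$. Write $\Lambda=\Z\frac{p}{p'}a$ in lowest terms with $p>0$, and suppose $F_0\subset Y$. Then $F_0$ and $F_c$ lie on a line of $Y'$. Since $\Lambda'\cap\Q c=\Z pc$, we get $F_0\subset Y(\Z pc,F_c)$. Taking $c$ independent of $e$ and repeating this step, we get $F_0\subset Y(\Z pe,F_e)$. The weight $e-f$ at $F_e$ is therefore congruent modulo $\Z pe$ to a weight at $F_0$, up to sign. That weight must be proportional to $f$. Hence $p=1$ and $a\in\Lambda$. Conversely, $F_0$ always lies in $Y(\Q c,F_c)$. The same argument with $a$ and $c$ exchanged gives $F_0\subset Y(\Z a,F_a)$. This proves (i).

The model $Y'$ has type $2$ exactly when $F_a$ and $F_c$ are joined in it by lines with both directions $a\pm c$. This means $a+c\in\Lambda'$, that is, $2a\in\Lambda$. Let $M$ be the sum of the $\mu_G$ over the vertices $G\neq F_a$ of $Y$. By Lemma \ref{std}(c) for $Y'$ and by (\ref{root}), the number of weights at $F_a$ in $\Lambda$ is
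\[
M\quad\mbox{if }2a\notin\Lambda,\qquad\qquad 2M+\mu_{F_a}-1\quad\mbox{if }2a\in\Lambda .
\]
By (i), the list in (ii) has the same number of members in $\Lambda$. This proves (ii).

Finally let $2a\notin\Lambda$, so that $Y'$ has type $1$. If $a$ is the only point of $A\cap(a+\Lambda)$, then $Y=F_a$ and (iii) is trivial. Otherwise let $x$ be the generator of $Y'$ with values $a$ and $c$ at $F_a$ and $F_c$. For $b\neq a$ in $A\cap(a+\Lambda)$, the lines of $Y'$ from $F_b$ to $F_a$ and to $F_c$ have directions $b-a$ and $b-c$. So $x$ has value $b$ at $F_b$. The computation (\ref{three}) gives $x^2=y$, and (iii) follows. \qed

\begin{cor}\label{ring}
We have $\cH_\Gamma=R[y]/\prod_F(y-a_F^2)^{\mu_F}$. Moreover $I_\Gamma(y^j)=0$ for $j<n$, and $c_\Gamma=I_\Gamma(y^n)$ is a nonzero rational number. In $\cH_\Gamma$,
\begin{equation}\label{anom}
p_1(X)=2(n-1)\,y+Q,\qquad Q=\sum_{b\in A}m_b\,b^2 .
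\end{equation}
\end{cor}

\pf For degree reasons $I_\Gamma(y^j)=0$ when $j<n$, and $c_\Gamma\in\Q$. By Poincar\'e duality on the vertices, the pairing $I_\Gamma(hh')$ is nondegenerate on $\bigoplus_FH^*(F)\otimes K$. This space has basis $1,y,\dots,y^n$, so $c_\Gamma\neq0$.

Write $h\in\cH_\Gamma$ as $\sum_{j\leq n}h_jy^j$ with $h_j\in K$. The conditions $I_\Gamma(hy^i)\in R$ for $i=0,\dots,n$ show in turn that $h_n,\dots,h_0\in R$. In particular $p_1(X)$ is a rational multiple of $y$ plus an element of $R$. By Proposition \ref{weights}(ii), its value at $F_a$ for $a\neq0$ is
\[
\sum_bm_b(a-b)^2-4a^2=2(n-1)a^2+Q .
\]
Comparing two such vertices gives (\ref{anom}). \qed

\section{\normalsize Vanishing of voa elliptic genera and Pontrjagin numbers}

\subsection{\normalsize The main theorem}

\begin{thm}\label{main}
Let $X$ be a closed connected spin manifold of dimension $4n$ with positive sectional curvature. If $T^9$ acts effectively on $X$ by isometries, then there is a rational number $c$ such that
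\[
p_\omega[X]=c\;p_\omega[\H P^n]
\]
for all Pontrjagin numbers.
\end{thm}

\begin{cor}\label{cor}
Under these assumptions $\Phi(X)=\sign(X)$. If moreover $p_1(X)$ is a torsion class, then all Pontrjagin numbers of $X$ vanish, and so does its Witten genus.
\end{cor}

\begin{rem}{\rm The curvature enters only through Proposition \ref{iso}. The number nine is the sum of the five in Theorem \ref{kww} and the four in that proposition. Replacing five by four, as in \cite{N}, replaces nine by eight with the same proof.}
\end{rem}

\subsection{\normalsize The vanishing theorem for a class}

Fix a class $\Gamma$ with $\mu(\Gamma)\geq3$. Let $V$ be the simple affine vertex operator algebra of $sl_2$ at level $n-1$. Its irreducible modules $M^0,\dots,M^{n-1}$ have as top levels the symmetric powers $\sym^j\C^2$. Let $h$ be the coroot and $c_V$ the central charge. For $\tau$ in the upper half plane and $q=e^{2\pi i\tau}$, put
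\[
\chi_j(z,\tau)={\rm Tr}_{M^j}\,e^{2\pi izh_0}q^{L(0)-c_V/24}
=q^{r_j}\Big(\frac{\sin2\pi(j+1)z}{\sin2\pi z}+O(q)\Big),
\]
where $r_j\in\Q$. These functions are entire, even and of period one in $z$.

For $g=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)\in SL_2(\Z)$ write $\sigma=\gamma\tau+\delta$. There is an invertible constant matrix $\rho(g)$ such that, for $m\in\Z$,
\begin{equation}\label{chi}
\begin{split}
\chi_j(z+m\tau,\tau)&=e^{-2\pi i(n-1)(m^2\tau+2mz)}\chi_j(z,\tau),\\
\chi_j(z/\sigma,g\tau)&=e^{2\pi i(n-1)\gamma z^2/\sigma}\sum_l\rho_{jl}(g)\chi_l(z,\tau)
\end{split}
\end{equation}
(see \cite[Chapter 13]{K}, \cite[Section 1]{DLM}). In terms of the odd Jacobi theta function, set
\[
f(z,\tau)=\frac{\theta'(0,\tau)}{\theta(z,\tau)}
=\frac{\pi}{\sin\pi z}\prod_{m\geq1}\frac{(1-q^m)^2}{(1-q^me^{2\pi iz})(1-q^me^{-2\pi iz})}.
\]
For even $m$ we have $f(z+m,\tau)=f(z,\tau)$ and
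\begin{equation}\label{theta}
f(z+m\tau,\tau)=e^{\pi i(m^2\tau+2mz)}f(z,\tau),\qquad
f(z/\sigma,g\tau)=\sigma e^{-\pi i\gamma z^2/\sigma}f(z,\tau).
\end{equation}

We regard elements of $L_\Q$ as linear functions of $u\in\t_\C$, so that $\lambda\in L$ is the character $\exp u\mapsto e^{2\pi i\lambda(u)}$. At a vertex $F=F_a$, let $\pm\zeta$ be the formal roots of $TF\otimes\C$, and let $w+\xi$ be the equivariant Chern roots of $N_F$. Define
\begin{equation}\label{Fj}
\cF_j(u,\tau)=\sum_{F\in\Gamma}\int_F\prod_\zeta\zeta f(\zeta,\tau)\ \prod_{w,\xi}f(w(u)+\xi,\tau)\ \chi_j(a(u)+x_a,\tau).
\end{equation}
The sign of $a$ does not matter. If $\Gamma$ were the whole fixed set and $y$ came from a principal $SU(2)$-bundle, this would be the voa elliptic genus of \cite{DLM} attached to $M^j$, up to a constant. The function $\cF_j$ is meromorphic. Its possible poles lie on the hypersurfaces $\lambda(u)=r+r'\tau$, with $\lambda\in L$ primitive and $r,r'\in\Q$.

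\begin{thm}\label{van}
The functions $\cF_0,\dots,\cF_{n-1}$ vanish identically.
\end{thm}

The proof follows the plan of \cite[Section 2]{DLM}. At each vertex, (\ref{anom}) reads
\begin{equation}\label{anomF}
\sum\zeta^2+\sum(w(u)+\xi)^2-2(n-1)(a(u)+x_a)^2=Q(u).
\end{equation}

\begin{lem}\label{trans}
Let $\nu\in\t$ satisfy $\lambda(\nu)\in2\Z$ for all $\lambda\in L$. Then $\cF_j(u+\nu,\tau)=\cF_j(u,\tau)$, and
\begin{align}
\cF_j(u+\tau\nu,\tau)&=e^{\pi i(Q(u+\tau\nu)-Q(u))/\tau}\,\cF_j(u,\tau),\label{ell}\\
\cF_j(u/\sigma,g\tau)&=\sigma^{2n}e^{-\pi i\gamma Q(u)/\sigma}\sum_l\rho_{jl}(g)\,\cF_l(u,\tau).\label{mod}
\end{align}
\end{lem}

\pf Since $2a\in L$, each $a(\nu)$ is an integer, and the periodicity is clear. By (\ref{chi}) and (\ref{theta}), the shift by $\tau\nu$ multiplies the integrand at $F$ by the exponential of $\pi i/\tau$ times the increment of the left side of (\ref{anomF}). This gives (\ref{ell}).

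For (\ref{mod}), divide the classes $\zeta,\xi,x_a$ by $\sigma$. This multiplies the integral over $F$ by $\sigma^{-\dim F/2}$, for which we compensate. Now apply (\ref{chi}) and (\ref{theta}). Each normal root contributes a factor $\sigma$, so the total power is $\sigma^{2n}$. The exponentials combine by (\ref{anomF}). \qed

\begin{lem}\label{real}
For primitive $\lambda\in L$ and $r\in\Q$, no $\cF_j$ has a pole along $\lambda(u)=r$.
\end{lem}

\pf Let $m$ be the denominator of $r$ and $\Lambda=\Z m\lambda$. Choose a real point $t\in\t$ with $\lambda(t)=r$ such that the weights taking integral values at $t$ are exactly those in $\Lambda$. The manifolds $Y=Y(\Lambda,F)$ with $F\in\Gamma$ are then fixed components of $\exp t$, and their vertices partition $\Gamma$. We consider the terms of $\cF_j(t+u,\tau)$ belonging to one $Y$, for small $u$.

Omit the factor $\chi_j$ for the moment. Up to a constant, the coefficient of a power of $q$ in such a term is the Lefschetz contribution of the vertex for an operator $D\otimes E$. Here $E$ is the corresponding coefficient of $\bigotimes_{k\geq1}\sym_{q^k}(T_\C X-4n)$. The Lefschetz formula has a local form near $\exp t$ (see \cite{BV}, \cite[Chapter 8]{BGV}). It provides an equivariant class $\alpha_E(u)$ on $Y$, analytic near $u=0$, such that the contribution of each $F\subset Y$ is $\int_F\alpha_E(u)/e(N_{F/Y})$. The spin structure ensures that the signs at the different vertices come from one orientation of $Y$, as in \cite{BT}.

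The factors $\chi_j$ also come from a single class on $Y$. If $F_0$ is the only vertex of $Y$, this class is $\chi_j(\sqrt y,\tau)$. Otherwise choose $F_a\subset Y$ with $a\neq0$. By Proposition \ref{weights}(i) we may label the vertices of $Y$ by points $b\in a+\Lambda$. Then $b(t)\equiv a(t)$ modulo $\Z$, and the factor at $F_b$ is
\[
\chi_j(a(t)+b(u)+x_b,\tau).
\]
If $2a\notin\Lambda$, this is the restriction of $\chi_j(a(t)+x,\tau)$, with $x$ as in Proposition \ref{weights}(iii). If $2a\in\Lambda$, then $2a(t)\in\Z$, so $\chi_j(a(t)+z,\tau)$ is an entire function of $z^2$. We substitute $y$ for $z^2$.

By localization on $Y$, each coefficient in the $q$-expansion of the sum of these terms is the integral over $Y$ of a class analytic in $u$. So it is holomorphic at $u=0$. For large $k$, the function $\lambda(u)^kq^{-r_j}\cF_j(t+u,\tau)$ is holomorphic near $(u,q)=(0,0)$, and we have shown that all its coefficients in $q$ are divisible by $\lambda(u)^k$. Hence the function itself is divisible by $\lambda(u)^k$. Since the hypersurface $\lambda(u)=r$ is irreducible, it is not a polar divisor. \qed

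\noindent{\bf Proof of Theorem \ref{van}:} A possible polar divisor can be written as $\lambda(u)=r(\gamma\tau+\delta)$ with $r\in\Q$ and $\gamma,\delta$ coprime integers. Complete $(\gamma,\delta)$ to $g\in SL_2(\Z)$. The map $(u,\tau)\mapsto(u/\sigma,g\tau)$ carries this divisor to $\lambda(u)=r$. Since $\rho(g)$ is invertible, (\ref{mod}) and Lemma \ref{real} show that no $\cF_j$ has a pole there. So all $\cF_j$ are holomorphic.

The form $Q$ is a nonzero sum of squares. Choose $\nu$ as in Lemma \ref{trans} with $Q(\nu)>0$. For fixed $u$ and $\tau$, the entire function $\phi(s)=\cF_j(u+s\nu,\tau)$ satisfies
\[
\phi(s+1)=\phi(s),\qquad \phi(s+\tau)=C\,e^{2\pi iQ(\nu)s}\phi(s)
\]
with a constant $C\neq0$. If $\phi\neq0$, the argument principle gives $-Q(\nu)$ zeros in a period parallelogram, which is absurd. \qed

\subsection{\normalsize Proof of Theorem \ref{main}}

Let $\Gamma$ be a class with $\mu(\Gamma)\geq3$. By Corollary \ref{ring}, setting the elements of $L$ equal to zero gives a homomorphism from $\cH_\Gamma$ onto $B=\Q[y]/(y^{n+1})$. On elements of degree $4n$, the map $I_\Gamma$ is $c_\Gamma$ times the coefficient of $y^n$ in the image. Let $p_\Gamma,\hat A_\Gamma\in B$ be the images of the total Pontrjagin class and of the $\hat A$-class. Write $y=z^2$, and put
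\[
s_j=\frac{\sinh(j+1)z}{\sinh z}\in B .
\]
Expand (\ref{Fj}) at $u=0$, take the coefficient of $q^{r_j}$, and absorb the powers of $2\pi i$ by homogeneity. Theorem \ref{van} then gives
\begin{equation}\label{eqs}
[y^n]\,(\hat A_\Gamma\,s_j)=0,\qquad j=0,\dots,n-1 .
\end{equation}

The element $s_j$ is a polynomial of degree $j$ in $\cosh z-1=y/2+\cdots$. So $s_0,\dots,s_{n-1}$ are linearly independent in $B$. The pairing $[y^n](hh')$ is perfect and $\dim B=n+1$. Hence the solutions of (\ref{eqs}) form a space of dimension one.

The total Pontrjagin class of $\H P^n$ is $(1+y)^{2n+2}(1+4y)^{-1}$, so that
\[
\hat A(\H P^n)=\Big(\frac{z/2}{\sinh(z/2)}\Big)^{2n+2}\frac{\sinh z}{z}.
\]
This class also solves (\ref{eqs}). Indeed, with $t=e^z$,
\[
[y^n]\big(\hat A(\H P^n)s_j\big)
={\rm Res}_{t=1}\,\frac{(t^{j+1}-t^{-j-1})\,t^{n}}{2(t-1)^{2n+2}}\,dt ,
\]
and for $j\leq n-1$ this differential has no other pole on the Riemann sphere.

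Both solutions have constant term one, so $\hat A_\Gamma=\hat A(\H P^n)$. The $\hat A$-class determines the rational Pontrjagin classes, because every even Taylor coefficient of positive degree in $\log\frac{z/2}{\sinh(z/2)}$ is nonzero. Thus $p_\Gamma=p(\H P^n)$. Orienting $\H P^n$ by $y^n$, we obtain
\[
I_\Gamma(p_\omega)=c_\Gamma\,p_\omega[\H P^n].
\]
The classes with $\mu(\Gamma)\leq2$ contribute nothing, by Lemma \ref{small}. The theorem now follows from (\ref{sum}), with $c=\sum c_\Gamma$. \qed

\noindent{\bf Proof of Corollary \ref{cor}:} The elliptic genus and the signature are linear in the Pontrjagin numbers, and $\Phi(\H P^n)=\sign(\H P^n)$ \cite{HBJ}. This proves the first statement. If $p_1(X)$ is torsion, then $0=p_1^n[X]=c\,(2n-2)^n$. Here $n>1$, since $T^9$ acts effectively. So $c=0$. \qed

\end{document}
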